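\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\cc}{\mathfrak c}

\begin{document}

\title{Projective maps of sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $M$ is a complete connected sub-Riemannian manifold of dimension at least two, then either the affine maps have index at most two in the group of diffeomorphisms that preserve unparametrised geodesics, or $M$ is Riemannian with constant positive curvature. Thus the projective Lichnerowicz conjecture holds in sub-Riemannian geometry, in every step and without equiregularity.
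\end{abstract}

\maketitle

\section{Introduction}

Riemannian metrics with the same unparametrised geodesics were classified, near generic points, by T.~Levi-Civita \cite{LC}.
The best known global problem of the subject is the conjecture attributed to A.~Lichnerowicz: on a complete manifold that is not covered by a round sphere, a connected group that preserves geodesics also preserves their affine parameters.
V.~S.~Matveev \cite{Mat07} proved this, and later A.~Zeghib \cite{Zeg} and Matveev \cite{Mat18} dealt with disconnected groups.
The sub-Riemannian theory, now motivated by inverse problems of optimal control, starts with I.~Zelenko's work on contact and quasi-contact distributions \cite{Zel}.
F.~Jean, S.~Maslovskaya and Zelenko \cite{JMZ19,JMZ21} proved rigidity theorems for generic structures, conjectured a normal form near the so-called stable points, and described the classification of all pairs of equivalent metrics as open.
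C.~Sinkule and Zelenko \cite{SZ} recently established the normal form for distributions of step two.
As far as we know, neither the behaviour at the remaining points nor Lichnerowicz's problem has been settled for sub-Riemannian manifolds.

We settle both, for all bracket-generating distributions of constant rank.
On a complete manifold that is not Riemannian, the affine maps have index at most two in the projective maps, and this bound is attained.

Our argument has parallels with the proof of M.~G.~Cowling and A.~Ottazzi's theorem on conformal maps of Carnot groups \cite{CO}.
They extend the inner product canonically from the first stratum to the others, so that a dilation factor may be read off on a higher stratum, where a commuting central flow prevents it from varying.
Here the counterpart of the dilation factor is the tensor $L$ that compares two metrics.
It extends to the higher strata, and its eigenvalues there cannot vary.
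Moreover, the canonical norm of \cite{CO} on the second stratum, followed along central directions, gives one linear differential equation that governs all equivalent metrics at once.
As in \cite{CO}, we finish by letting a map act on a finite-dimensional space.
We also borrow from the Riemannian theory.
The comparison of two symplectic forms and the integrals $I_s$ are due to P.~Topalov and Matveev \cite{TM} (see also \cite{Tab}), Lemma \ref{lem:two} adapts an argument of V.~Kiosak and Matveev \cite{KM}, and the action on a pencil of metrics is used in \cite{Mat07,Zeg,Mat18}.

Section 2 contains the background.
In Section 3, we show that near every point, stable or not, an equivalent pair is a warped product over a Riemannian pair.
The normal form at stable points enters only as an intermediate step, which we prove because we need it in arbitrary step.
In Section 4, we show that if two complete non-Riemannian metrics are projectively but not affinely equivalent, then they generate all the equivalent metrics.
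Section 5 contains the main theorem, and a local version for Carnot groups.

\section{Sub-Riemannian manifolds and projective equivalence}

We fix notation for geodesics, describe how an equivalence acts on covectors, and collect the Riemannian facts that we use.

\subsection{Geodesics}
Throughout, $M$ is a connected manifold, $D$ is a bracket-generating subbundle of $TM$ of rank $m\geq2$, and $g=\ip{\cdot,\cdot}$ is a metric on $D$. All data are smooth.
We call $g$ \emph{complete} if its Carnot--Carath\'eodory distance is complete; then closed balls are compact and normal geodesics are defined for all time \cite{ABB}.

Let $\pi:T^*M\to M$ be the projection, $\theta$ the Liouville form, and $\omega=d\theta$.
For a function $K$ on $T^*M$, define $\vec K$ by $\omega(\vec K,\cdot)=-dK$, and put $\{K,K'\}=\vec KK'$.
A covector $p$ at $q$ determines $v=v(p)\in D_q$ by $p|_D=\ip{v,\cdot}$.
We set $h=\frac12|v|^2$ and $S=\{p:|v|=1\}$, and call $K$ a \emph{first integral} if $\{h,K\}=0$.
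The \emph{normal geodesics} are the projections of the orbits of $\vec h$ on which $h>0$.
The \emph{abnormal geodesics} depend only on $D$.
The word \emph{geodesic} covers both kinds.

\begin{lemma}\label{lem:chow}
\begin{enumerate}[(i)]
\item Let $U$ be an open subset of $S$ such that $v(U\cap T^*_qM)$ spans $D_q$ for all $q$, and let $Z\subseteq M$. If each orbit segment of $\vec h$ in $U$ lies entirely over $Z$ or entirely over $M\setminus Z$, then $Z=\emptyset$ or $Z=M$.
\item A first integral that is quadratic on the fibres and vanishes over a nonempty open set vanishes identically.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $p_1,\dots,p_m\in U$ over $q$ such that the $v(p_i)$ form a basis.
Extend $p_i$ to a section of $U$ over a small hypersurface transverse to $v(p_i)$, and flow it out by $\vec h$.
We obtain sections $s_i$ of $U$ near $q$ that are tangent to $\vec h$.
The fields $v\circ s_i$ form a frame of $D$, and their flows preserve $Z$ and $M\setminus Z$.
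By Chow's theorem, both sets are open, and (i) follows.

For (ii), let $Z$ be the interior of the set over which the integral vanishes.
If an orbit passes over $Z$, then the integral vanishes near each point of the orbit.
As the integral is polynomial on the fibres, the orbit stays over $Z$.
Now apply (i) with $U=S$.
\end{proof}

\subsection{Ample covectors}
Let $D'$ be any subbundle of $TM$ with a metric, and let $X_1,\dots,X_l$ be a local orthonormal frame.
Put $u_i(p)=p(X_i)$ and $k=\frac12\sum u_i^2$.
If $Y=\sum f_jY_j$, where the $f_j$ are functions on $T^*M$ and the $Y_j$ are vector fields on $M$, set
\begin{equation}\label{eq:partial}
\partial Y=\sum_j(\vec kf_j)Y_j+\sum_{i,j}u_if_j[X_i,Y_j].
\end{equation}
Since $\vec k=\sum u_i\vec u_i$ and $\vec u_i$ projects to $X_i$, every vector field $\eta$ on $T^*M$ satisfies
\begin{equation}\label{eq:bracket}
\pi_*[\vec k,\eta]=\partial(\pi_*\eta)-\sum_i(\eta u_i)X_i .
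\end{equation}
Let $\mathcal F(p)$ be the span of all the vectors $(\partial^jX_i)(p)$, where $j\geq0$.

When $D'=D$, the covector $p$ at $q$ is \emph{ample} if $\mathcal F(p)=T_qM$.
Ampleness is an open condition and is invariant under scaling.
A.~Agrachev, D.~Barilari and L.~Rizzi proved that \emph{the ample covectors are dense in every fibre of $T^*M$}; see \cite[Proposition 5.23]{ABR}.
From now on, $U$ is the set of ample covectors in $S$.

For general $D'$, let $\Delta'_q$ be the span of the iterated brackets of sections of $D'$ at $q$.
If $\dim\Delta'$ is constant near $q$, then we may apply the theorem just quoted to the leaf of $\Delta'$ through $q$.
It shows that $\mathcal F(p)=\Delta'_q$ for an open dense set of $p\in T^*_qM$.

\begin{lemma}\label{lem:forms}
Suppose that $\vec k$ is tangent to $S$, and that $\beta$ is a $\vec k$-invariant $1$-form on an open subset of $S$.
If $\beta(\eta)=0$ whenever $\pi_*\eta\in D'$, then $\beta_p(\eta)=0$ whenever $\pi_*\eta\in\mathcal F(p)$.
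\end{lemma}

\begin{proof}
If $\beta$ annihilates a vector field $\eta$, then it annihilates $[\vec k,\eta]$.
Start with lifts of the $X_i$ to $S$, and use \eqref{eq:bracket} inductively.
\end{proof}

\subsection{Equivalent metrics}
A metric $\bar g$ on $D$ is \emph{projectively equivalent} to $g$ if the two metrics have locally the same geodesics up to reparametrisation.
It is \emph{affinely equivalent} to $g$ if the reparametrisations may be taken to be affine.
A diffeomorphism $\psi$ that preserves $D$ is \emph{projective} or \emph{affine} if $\psi^*g$ is equivalent to $g$ in the corresponding sense.

The \emph{tensor of $\bar g$} is the positive symmetric endomorphism $L$ of $D$ such that
\begin{equation}\label{eq:L}
\bar g=(\det L)^{-1}\ip{L^{-1}\cdot,\cdot}.
\end{equation}
We put $\kappa=(\det L\,\ip{L^{-1}v,v})^{1/2}$, so that the $\bar g$-length of $v$ is $\kappa/\det L$.
The next lemma is a form of \cite[Proposition 3.4]{JMZ19}.

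\begin{lemma}\label{lem:Phi}
If $\bar g$ is projectively equivalent to $g$, then there is a smooth map $\Phi:U\to\{\bar h=\frac12\}$ that covers the identity of $M$, sends orbits of $\vec h$ to reparametrised Hamiltonian orbits of $\bar h$, and satisfies
\begin{equation}\label{eq:Phi}
\Phi(p)|_D=\kappa^{-1}\ip{L^{-1}v,\cdot}.
\end{equation}
\end{lemma}

\begin{proof}
Take a $\bar g$-orthonormal frame $\bar X_i$, and write $v=\sum v_i\bar X_i$.
Define $\bar\partial$ by \eqref{eq:partial}, with $k=h$ and with $v_i,\bar X_i$ in place of $u_i,X_i$.
Then $\bar\partial Y-\partial Y$ lies in $D$, so the vectors $\bar\partial^j\bar X_i$ also span $\mathcal F(p)$.

Let $\gamma$ be the geodesic defined by $p\in U$.
Near $t=0$ it has a lift $\zeta(t)$ that is either abnormal, or a reparametrised orbit of $\bar h$ on which $\bar h=\frac12$.
In both cases, Hamilton's equations say that $\frac{d}{dt}\zeta(Y)=\zeta(\bar\partial Y)$, where $Y$ is evaluated along the orbit of $p$. Hence
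\[
\zeta(\bar\partial^j\bar X_i)=\frac{d^j}{dt^j}\,\zeta(\bar X_i).
\]
For an abnormal lift the right-hand sides vanish, so $\zeta(0)=0$, which is impossible.
Thus the lift is normal, and $\zeta|_D$ is given by \eqref{eq:Phi}.
The right-hand sides at $t=0$ are now smooth functions of $p$, and they determine $\Phi(p):=\zeta(0)$ uniquely and smoothly.
By uniqueness, $\Phi$ maps the orbit of $p$ to $\zeta$.
\end{proof}

\subsection{Riemannian metrics}
Suppose in this subsection that $D=TM$; we allow any dimension.
N.~S.~Sinjukov \cite{Sin} showed that $g$ and $\bar g$ are projectively equivalent if and only if
\begin{equation}\label{eq:sin}
(\nabla_XL)Y=\ip{\Lambda,Y}X+\ip{X,Y}\Lambda,\qquad\text{where }\Lambda=\tfrac12\nabla\tr L .
\end{equation}
We then call $(g,L)$ \emph{compatible}.
If the constant $c$ is nowhere an eigenvalue of $L$, then \eqref{eq:sin} gives
\begin{equation}\label{eq:logdet}
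\tfrac12\nabla\log|\det(L-c)|=(L-c)^{-1}\Lambda .
\end{equation}

Levi-Civita's examples \cite{LC} are as follows.
Let $(M_a,g_a)$ be Riemannian manifolds.
Let $\lambda_a$ be a positive function on $M_a$, constant if $\dim M_a>1$, and suppose that these functions take distinct values.
Then $\sum_a\prod_{b\neq a}|\lambda_a-\lambda_b|\,g_a$ and $\bigoplus_a\lambda_a$ are compatible on $\prod_aM_a$.

\begin{lemma}\label{lem:warp}
Suppose that $(g_0,L_0)$ is compatible on $M_0$, and that the constants $c_1,\dots,c_r$ are nowhere eigenvalues of $L_0$.
For any Riemannian manifolds $(M_i,g_i)$, the metric $g_0+\sum_i|\det(L_0-c_i)|\,g_i$ and the tensor $L=L_0\oplus c_1\oplus\dots\oplus c_r$ are compatible on $M_0\times\dots\times M_r$.
\end{lemma}

\begin{proof}
Put $V_i=(L_0-c_i)^{-1}\Lambda$.
Let $X$ be a vector field on $M_0$, and let $Y,Y'$ be vector fields on $M_i$.
By \eqref{eq:logdet} and the formulae for warped products, $\nabla_XY=\nabla_YX=\ip{V_i,X}Y$, and $\nabla_YY'+\ip{Y,Y'}V_i$ is tangent to $M_i$.
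Hence $(\nabla_YL)X=\ip{\Lambda,X}Y$ and $(\nabla_YL)Y'=\ip{Y,Y'}\Lambda$.
The other components of $\nabla L$ that involve the factors $M_i$ vanish.
\end{proof}

The Riemannian case of our main theorem is due to Matveev \cite{Mat18}.

\begin{theorem}\label{thm:matveev}
On a complete connected Riemannian manifold of dimension at least two whose sectional curvature is not a positive constant, the affine maps have index at most two in the projective maps.
\end{theorem}

\section{Constant eigenvalues}

In this section, $\bar g$ is projectively equivalent to $g$, and $\bar\omega=\Phi^*\omega$ on $U$.
We write $\adj$ for the adjugate, and set
\[
I_s=\tfrac12\ip{\adj(s-L)v,v}\qquad\forall s\in\R .
\]

\begin{lemma}\label{lem:integrals}
Each $I_s$ is a first integral. In particular, so is $\kappa^2=2(-1)^{m-1}I_0$.
\end{lemma}

\begin{proof}
The forms $\omega|_S$ and $\bar\omega$ are closed and annihilate $\vec h$, and the kernel of the first is $\R\vec h$.
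So there is an endomorphism $R$ of $TU/\R\vec h$ such that $\bar\omega=\omega(R\cdot,\cdot)$, and $R$ is invariant under the flow.
Its spectrum is therefore constant along orbits.

A vertical vector $\xi\in T_pS$ is a covector that annihilates $v$.
Let $w\in v^\perp\subset D$ be dual to $\xi|_D$.
The vector $\Phi_*\xi$ is vertical, and $\bar\omega(\xi,\eta)=(\Phi_*\xi)(\pi_*\eta)$, so $R\xi=\Phi_*\xi$.
Differentiating \eqref{eq:Phi}, we obtain $(\Phi_*\xi)|_D=\ip{Bw,\cdot}$, where
\begin{equation}\label{eq:B}
B=\kappa^{-1}\Pi L^{-1}\quad\text{and}\quad \Pi x=x-\frac{\ip{x,v}}{\ip{L^{-1}v,v}}\,L^{-1}v .
\end{equation}
The operator $B$ is symmetric, and $Bv=0$.
The surjection $\xi\mapsto w$ intertwines $R$ and $B|_{v^\perp}$, so the eigenvalues of $B|_{v^\perp}$ are eigenvalues of $R$.
When ordered, they are continuous, and so they are constant along orbits.

Let $C$ be the compression of $L$ to $v^\perp$.
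By Cramer's rule, $\det(s-C)=2I_s$ and $\det C=\kappa^2$.
Also $BCw=BLw=\kappa^{-1}w$ for all $w\in v^\perp$.
Hence $B|_{v^\perp}=(\kappa C)^{-1}$, which has determinant $\kappa^{-m-1}$.
Thus $\kappa$ is constant along orbits in $U$, and then so are the eigenvalues of $C$.
The lemma follows by density and homogeneity.
\end{proof}

\begin{lemma}\label{lem:identity}
The functions $I_s$ Poisson commute, and on $U$,
\begin{equation}\label{eq:identity}
s\kappa\,\bar\omega(\vec I_s,\cdot)+dI_s-2I_s\,\kappa^{-1}d\kappa=0 .
\end{equation}
\end{lemma}

\begin{proof}
Denote the left-hand side by $\beta$.
By Lemma \ref{lem:integrals}, $\beta$ is $\vec h$-invariant and $\beta(\vec h)=0$.
Put $y=\pi_*\vec I_s=\adj(s-L)v$.
Then $sL^{-1}y=y+\det(s-L)L^{-1}v$, so $s\kappa By=\Pi y$.
For $\xi$ and $w$ as in the previous proof,
\[
\bar\omega(\vec I_s,\xi)=-\ip{By,w},\qquad dI_s(\xi)=\ip{y,w},\qquad
\frac{d\kappa(\xi)}{\kappa}=\frac{\ip{L^{-1}v,w}}{\ip{L^{-1}v,v}} .
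\]
Since $\ip{y,v}=2I_s$, it follows from \eqref{eq:B} that $\beta(\xi)=0$.
By invariance, $\beta$ also annihilates $[\vec h,\xi]$ for each vertical field $\xi$, and $\pi_*[\vec h,\xi]=-w$ by \eqref{eq:bracket}.
So $\beta$ vanishes on $\pi_*^{-1}D$, and $\beta=0$ by Lemma \ref{lem:forms}.

Evaluating \eqref{eq:identity} on $\vec I_s$ gives $I_s\{I_s,\kappa\}=0$.
Both factors are polynomials in $s$ and the first is nonzero, so $\{I_s,\kappa\}=0$.
Evaluating on $\vec I_t$ now gives $s\kappa\,\bar\omega(\vec I_s,\vec I_t)=\{I_s,I_t\}$.
Exchanging $s$ and $t$, we deduce that $(s-t)\{I_s,I_t\}=0$.
\end{proof}

A point is \emph{stable} if the number of distinct eigenvalues of $L$ is constant near it.
The stable points form an open dense set.
Near a stable point, the distinct eigenvalues $\lambda_a$ and the eigenspaces $D_a$ are smooth.
Let $m_a$ be the rank of $D_a$, let $\Delta_a$ be spanned by the iterated brackets of its sections, and put $\sigma_a=\prod_{b\neq a}|\lambda_a-\lambda_b|$.
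The next lemma is the normal form proposed in \cite{JMZ19}, together with a formula for $\Phi$ that will take us to the other points.

\begin{lemma}\label{lem:stable}
A stable point has a neighbourhood $\prod_aM_a$ on which $\Delta_a=TM_a$.
The function $\lambda_a$, the bundle $D_a$ and the metric $\sigma_a^{-1}g|_{D_a}$ depend only on the variables of $M_a$, and $\lambda_a$ is constant if $m_a\geq2$.
For all $p\in U$ over this neighbourhood,
\begin{equation}\label{eq:linear}
\kappa\,\Phi(p)|_{\Delta_a}=\lambda_a^{-1}p|_{\Delta_a}.
\end{equation}
\end{lemma}

\begin{proof}
Let $v_a$ be the component of $v$ in $D_a$. Then
\[
I_s=K_s\prod_a(s-\lambda_a)^{m_a-1},\quad\text{where}\quad K_s=\frac12\sum_a|v_a|^2\prod_{b\neq a}(s-\lambda_b).
\]
If $m_a\geq2$, then $\lambda_a$ is a root of $I_s$, so it is constant along normal geodesics, and hence constant.
Therefore the $K_s$ are commuting first integrals, and they too satisfy \eqref{eq:identity}.

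First, we show that the $\Delta_a$ span $TM$.
Put $k_a=K_{\lambda_a}=\pm\frac12\sigma_a|v_a|^2$, and let $K'_a$ be the $s$-derivative of $K_s$ at $\lambda_a$.
By the chain rule, $\{h,k_a\}=K'_a\,v\lambda_a$.
If $v\in D_b\setminus\{0\}$ and $b\neq a$, then $dk_a=0$ and $K_a'\neq0$.
So $\lambda_a$ is constant along $D_b$.
The chain rule and the equation $\{K_s,K_t\}=0$ now give $\{k_a,k_b\}=0$.
For frames $X_i$ of $D_a$ and $Y_j$ of $D_b$ that are orthonormal for $\sigma_a^{-1}g$ and $\sigma_b^{-1}g$, this reads
\[
\sum_{i,j}p(X_i)\,p(Y_j)\,p([X_i,Y_j])=0\qquad\forall p .
\]
We may add to $p$ any covector that annihilates $D_a+D_b$, so $[X_i,Y_j]$ lies in $D_a+D_b$.
Let $\mathcal L_a$ be the module generated by the iterated brackets of sections of $D_a$.
The Jacobi identity and induction show that $[\mathcal L_a,\Gamma(D_b)]\subseteq\mathcal L_a+\Gamma(D_b)$, and then that $[\mathcal L_a,\mathcal L_b]\subseteq\mathcal L_a+\mathcal L_b$.
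As $D$ is bracket-generating, $\sum_a\Delta_a=TM$ at every point.

Next, we prove \eqref{eq:linear} generically.
If $m_a=1$, then $\Delta_a=D_a$ and it follows from \eqref{eq:Phi}.
Otherwise $\lambda_a$ is constant, and $k=k_a$ is a first integral that commutes with $\kappa$.
By \eqref{eq:Phi}, $(\Phi^*\theta)(\vec k)=2k/(\kappa\lambda_a)$.
Cartan's formula and \eqref{eq:identity} show that the Lie derivative of $\kappa\Phi^*\theta$ along $\vec k$ is
\[
\kappa\,\bar\omega(\vec k,\cdot)+\kappa\,d\Bigl(\frac{2k}{\kappa\lambda_a}\Bigr)=\lambda_a^{-1}dk .
\]
The Lie derivative of $\theta$ is $dk$.
Thus $\kappa\Phi^*\theta-\lambda_a^{-1}\theta$ is $\vec k$-invariant, and it vanishes on $\pi_*^{-1}D_a$.
We apply Lemma \ref{lem:forms} with $D'=D_a$.
If $q$ lies in the open dense set where every $\dim\Delta_a$ is locally constant, then \eqref{eq:linear} holds for all $a$ and for an open dense set of $p\in S\cap T^*_qM$.

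Third, we show that the sum of the $\Delta_a$ is direct.
Suppose that $\sum w_a=0$ at such a point $q$, where $w_a\in\Delta_a$.
By \eqref{eq:linear}, $p(\sum\lambda_a^{-1}w_a)=0$ for a spanning set of covectors $p$, so $\sum\lambda_a^{-1}w_a=0$.
Iterating, and using Vandermonde's determinant, we find that all the $w_a$ vanish.
Hence $\sum\dim\Delta_a=\dim M$ on a dense set.
Each $\dim\Delta_a$ is lower semicontinuous, and the $\Delta_a$ always span, so the equality holds everywhere and the dimensions are locally constant.
All sums of the bundles $\Delta_a$ are involutive, so Frobenius's theorem gives the product structure.
By continuity, \eqref{eq:linear} holds for all $p$ in $U$.

Finally, in product coordinates $(x_a,p_a)$, the function $k_a$ involves only the momenta $p_a$. So
\[
0=\{k_a,k_b\}=\partial_{p_a}k_a\cdot\partial_{x_a}k_b-\partial_{p_b}k_b\cdot\partial_{x_b}k_a \qquad(a\neq b).
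\]
The two terms have different degrees in $p_a$, so both vanish.
Hence $k_b$, like $\lambda_b$, is constant in the directions of $D_a$, and therefore independent of $x_a$.
\end{proof}

\begin{corollary}\label{cor:affine}
The following are equivalent:
\begin{enumerate}[(i)]
\item $g$ and $\bar g$ are affinely equivalent;
\item $\det L$ is constant;
\item the eigenvalues of $L$ are constant.
\end{enumerate}
\end{corollary}

\begin{proof}
A normal geodesic of $g$ has $\bar g$-speed $\kappa/\det L$, and $\kappa$ is constant along it, so (i) and (ii) are equivalent.
Near a stable point, the $\lambda_a$ depend on separate variables.
So (ii) implies that the characteristic polynomial of $L$ is locally constant on a dense open set, and hence constant.
\end{proof}

We can now describe equivalent pairs near every point. The factor $M_0$ below may be a single point.

\begin{theorem}\label{thm:local}
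Suppose that $D\neq TM$.
There are constants $0<c_1<\dots<c_r$, where $r\geq1$, and a splitting $TM=\Delta_0\oplus\dots\oplus\Delta_r$, with the following properties.
Every point has a neighbourhood $M_0\times\dots\times M_r$ on which $\Delta_i=TM_i$, $D=TM_0\oplus D_1\oplus\dots\oplus D_r$, and
\begin{equation}\label{eq:warped}
g=g_0+\sum_{i=1}^r|\det(L_0-c_i)|\,g_i,\qquad L=L_0\oplus c_1\oplus\dots\oplus c_r .
\end{equation}
Here $(M_i,D_i,g_i)$ is a sub-Riemannian manifold with $D_i\neq TM_i$, the pair $(g_0,L_0)$ is a compatible Riemannian pair on $M_0$, and no $c_i$ is an eigenvalue of $L_0$ at any point.
Conversely, all such data, with $L_0$ positive, define projectively equivalent metrics.
\end{theorem}

\begin{proof}
First, we extend $L^{-1}$ to the whole tangent bundle.
At stable points, let $A$ act by $\lambda_a^{-1}$ on the space generated by the $\lambda_a$-eigenspace.
Then $p\circ A=\kappa\Phi(p)$ by \eqref{eq:linear}.
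Near any point, there are sections of $U$ that form a coframe, so this formula extends $A$ smoothly to $M$.
By continuity, $A|_D=L^{-1}$.
At a stable point, the eigenvalues of $A$ on $TM/D$ come from the eigenspaces of $L$ that are not integrable.
These have rank at least two, so the eigenvalues in question are locally constant.
Hence the characteristic polynomial of $A$ on $TM/D$ is constant on $M$.
Let $c_1^{-1},\dots,c_r^{-1}$ be its distinct roots.
Each $c_i$ is an eigenvalue of $L$ of multiplicity at least two, at stable points and hence everywhere.

Next, we show that the multiplicity of $c=c_i$ is constant.
Let $\nu$ be its least value, and let $W$ be the open set where this value is attained.
Let $K$ be the $(\nu-1)$th $s$-derivative of $I_s$ at $c$.
This first integral vanishes over $M\setminus W$.
Over $W$, it is a nonvanishing multiple of $|v_c|^2$, where $v_c$ is the component of $v$ in $\ker(L-c)$.

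We claim that $K(p)\neq0$ when $p\in U$ lies over $W$.
On $W$, the eigenvalue $c^{-1}$ of $A$ has constant multiplicity, so the sum $\Delta'$ of the other generalised eigenspaces is a smooth bundle.
The bundle $E=D+\Delta'=\ker(L-c)\oplus\Delta'$ is a proper subbundle of $TW$.
By Lemma \ref{lem:stable} and continuity, $[\Gamma(\Delta'),\Gamma(E)]\subseteq\Gamma(E)$.
If $K(p)=0$, then $v\in\Delta'$ along the orbit through $p$.
Using a frame adapted to the splitting $D=\ker(L-c)\oplus(D\cap\Delta')$ in \eqref{eq:partial}, we see that $\mathcal F(p)\subseteq E$.
So $p$ is not ample, as claimed.
Consequently, an orbit segment in $U$ lies over $W$ if $K\neq0$ on it, and over $M\setminus W$ otherwise.
By Lemma \ref{lem:chow}, $W=M$.

Now let $\Delta_i$ be the generalised eigenspace of $A$ for $c_i^{-1}$, and let $\Delta_0$ be the sum of the remaining ones.
These are smooth bundles, and $\Delta_0\subseteq D$.
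Their sums are involutive near stable points, and hence everywhere, so $M$ is locally a product.
Near a stable point, $M_0$ is the product of those factors in Lemma \ref{lem:stable} for which $D_a=TM_a$.
The weight $\sigma_a$ of the eigenvalue $c_i$ is a constant multiple of $|\det(L_0-c_i)|$, and $(g_0,L_0)$ is one of Levi-Civita's examples.
Thus \eqref{eq:warped} and \eqref{eq:sin} hold near stable points.
The remaining assertions about $D_i$, $g_i$, $g_0$ and $L_0$ are differential identities between smooth objects, so they hold everywhere.

For the converse, note that the Hamiltonian of each $g_i$ is a first integral.
So the normal geodesics of $g$ are the curves $(x_0,\gamma_1\circ\tau_1,\dots,\gamma_r\circ\tau_r)$, where $\gamma_i$ is a unit speed normal geodesic of $g_i$, and $(x_0,\tau_1,\dots,\tau_r)$ is a geodesic of the Riemannian metric obtained by replacing each $g_i$ by $d\tau_i^2$.
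The same holds for $\bar g$.
The two Riemannian metrics are projectively equivalent by Lemma \ref{lem:warp}.
\end{proof}

\begin{corollary}\label{cor:point}
Suppose that $D\neq TM$. If $g$ and $\bar g$ are proportional at one point, then $\bar g$ is a constant multiple of $g$.
\end{corollary}

\begin{proof}
The eigenvalue $c_1$ has multiplicity $m$ at that point, and hence everywhere.
\end{proof}

\section{Complete metrics}

We begin with a Riemannian lemma. It will be applied to the leaves of the central directions of $D$.

\begin{lemma}\label{lem:two}
Let $f$ be a positive function on a connected Riemannian manifold, and put $V=\nabla\log f$ and $H=f^{-1}\nabla^2f$.
Suppose that the equation
\begin{equation}\label{eq:P}
(\nabla_XP)Y=\ip{PV,Y}X+\ip{X,Y}PV
\end{equation}
has two linearly independent symmetric solutions $P$ and $P'$.
Put $\Lambda=PV$ and $\mu=\ip{\Lambda,V}$.
Then there is a constant $\rho$ such that
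\begin{equation}\label{eq:rho}
HP=\rho P,\qquad\nabla\Lambda=\mu\,\Id+\rho P,\qquad\nabla\mu=2\rho\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
A solution that vanishes at one point vanishes identically, so $P$ and $P'$ are independent at every point.
Since $\nabla_XV=HX-\ip{X,V}V$, we find that
\[
\nabla\Lambda=\mu\,\Id+PH\quad\text{and}\quad\nabla\mu=2H\Lambda .
\]
Also $\Lambda=\frac12\nabla\tr P$, so $\nabla\Lambda$ is symmetric and $P$ commutes with $H$.
The same applies to $P'$, and we use primes for the corresponding objects.

Fix a point, and let $E_1$ and $E_2$ be eigenspaces of $H$ with distinct eigenvalues $e_1$ and $e_2$.
Put $P_j=P|_{E_j}$ and $N=P_1\otimes1-1\otimes P_2$.
The curvature tensor $\Rm$ defines a symmetric operator $\mathcal R$ on $E_1\otimes E_2$ by
$\ip{\mathcal R(X\otimes Y),x\otimes y}=\ip{\Rm(X,Y)x,y}$.
For $X,x\in E_1$ and $Y,y\in E_2$, the Ricci identity applied to \eqref{eq:P} gives
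\[
\ip{[\Rm(X,Y),P]x,y}=e_1\ip{PX,x}\ip{Y,y}-e_2\ip{X,x}\ip{PY,y}.
\]
That is, $N\mathcal R=e_1N+(e_1-e_2)\,1\otimes P_2$.
Taking the transpose of the same identity for $P'$, we obtain $\mathcal RN'=e_1N'+(e_1-e_2)\,1\otimes P_2'$.
Computing $N\mathcal RN'$ in two ways gives $(1\otimes P_2)N'=N(1\otimes P_2')$, that is,
\[
P_1'\otimes P_2=P_1\otimes P_2' .
\]
If $P$ were nonzero on two eigenspaces of $H$, then these identities would force $P'$ to be a multiple of $P$.
So $P$ is nonzero on just one, and the identities show that $P'$ vanishes on all the others.
Thus \eqref{eq:rho} holds for both $P$ and $P'$, with one smooth function $\rho$.

It remains to show that $d\rho=0$.
Since $d\mu=\rho\,d\tr P$, the vectors $\Lambda$ and $\Lambda'$ are multiples of $\nabla\rho$ wherever $\nabla\rho\neq0$.
Suppose that $\nabla\rho\neq0$ on an open set, and shrink it so that $\rho\neq0$.
By \eqref{eq:rho}, neither $\Lambda$ nor $\mu$ vanishes on an open subset, so we may assume that neither vanishes.
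Then $\Lambda'=a\Lambda$ and $\mu'=a\mu$ for some function $a$.
Differentiating the first equation gives
\[
\rho(P'-aP)X=(Xa)\Lambda .
\]
The inner product with $V$ is $0=(Xa)\mu$.
So $P'=aP$, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:pencil}
Suppose that $D\neq TM$, and that $g$ and $\bar g$ are complete, and projectively but not affinely equivalent.
Then the tensor $L'$ of any metric that is projectively equivalent to $g$ is equal to $aL+b$ for some constants $a$ and $b$.
\end{theorem}

\begin{proof}
First, we describe the central directions.
For a covector $\zeta$ that annihilates $D_q$, define a skew operator $J_\zeta$ on $D_q$ by $\ip{J_\zeta X,Y}=\zeta([X,Y])$.
Its Hilbert--Schmidt norm $\|J_\zeta\|$ is dual to the canonical norm of \cite{CO} on the second stratum.
Let $\cc_q$ be the common kernel of the $J_\zeta$.
On the open dense set $M'$ where its dimension is locally constant, $\cc$ is the Cauchy characteristic bundle of $D$.
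It is involutive, it is not equal to $D$, and the flows of its sections preserve $D$.
These flows define a flat connection on the annihilator of $D$ along each leaf of $\cc$, and parallel transport preserves the condition $J_\zeta\neq0$.

In a chart given by Theorem \ref{thm:local} for $L$, the space $\cc$ is the sum of $TM_0$ and the characteristic spaces of the $D_i$.
So a leaf of $\cc$ is a union of leaves of $\Delta_0$, and has the local form $M_0\times\Sigma_1\times\dots\times\Sigma_r$.
By Lemma \ref{lem:warp}, the restriction of $(g,L)$ to the leaf is compatible.
Further, $J_\zeta$ is the sum of the operators $J_{\zeta_i}$, which act on the $D_i$, where $\zeta_i=\zeta|_{\Delta_i}$.
Hence $L$ commutes with every $J_\zeta$, and multiplication by $L$ preserves the space $\mathcal J_q$ of these operators.
All this applies equally to $L'$, with its own splitting.
For $J\in\mathcal J_q$, we have $L(L'J)=(L'J)L=L'(LJ)$.
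So multiplication by $L$ and by $L'$ are commuting symmetric operators on $\mathcal J_q$, and $\mathcal J_q$ has a basis of joint eigenvectors.

Next, we find an equation that both tensors satisfy.
By Corollary \ref{cor:affine}, there is a nonempty connected open set $O\subseteq M'$ on which $d\det L\neq0$.
Take $q\in O$ and $J_\zeta\neq0$ such that $LJ_\zeta=cJ_\zeta$ and $L'J_\zeta=c'J_\zeta$.
Let $\Sigma$ be the universal cover of the leaf of $\cc$ through $q$.
Extend $\zeta$ to be parallel along $\Sigma$, and put
\[
f=\|J_\zeta\|^{-1/2}\quad\text{and}\quad V=\nabla\log f,
\]
where $\nabla$ refers to $\Sigma$.
We have $c=c_i$ for some $i$, and $J_{\zeta_j}=0$ when $j\neq i$, at $q$ and hence along $\Sigma$.
In each chart, $\zeta_i$ depends only on the variables of $\Sigma_i$.
By \eqref{eq:warped}, $f^2$ is the product of $|\det(L_0-c)|$ and a function on $\Sigma_i$.
From \eqref{eq:logdet}, we deduce that $(L-c)V=\Lambda$, where $\Lambda$ is as in \eqref{eq:sin} for $L|_{T\Sigma}$.
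Thus $P=(L-c)|_{T\Sigma}$ satisfies \eqref{eq:P}.
The definition of $f$ is symmetric in $L$ and $L'$, so $P'=(L'-c')|_{T\Sigma}$ satisfies the same equation.
Note that $P$ is invertible on $\Delta_0$, and that $\Lambda(q)\neq0$ by \eqref{eq:logdet}.

Third, we show that $P'$ is a constant multiple of $P$.
Otherwise Lemma \ref{lem:two} applies.
Let $\gamma$ be a unit speed geodesic in the leaf of $\Delta_0$ through $q$, chosen so that $u=\det L\circ\gamma$ is not constant.
By \eqref{eq:warped}, $\gamma$ is a normal geodesic of $g$, so it is defined on $\R$; it also lifts to a geodesic of $\Sigma$.
As $\dot\gamma$ lies in the range of $P$, we have $(f\circ\gamma)''=\rho\,f\circ\gamma$.
Since $f$ is positive, $\rho\geq0$.
In a parallel orthonormal frame of $T\Sigma$ whose first vector is $\dot\gamma$, write
\[
L|_{T\Sigma}=\begin{pmatrix}x&y^t\\ y&C\end{pmatrix}.
\]
By \eqref{eq:P}, $C$ is constant and $\Lambda=(\frac12x',y')$.
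By \eqref{eq:rho}, $y''=\rho y$ and $x'''=4\rho x'$.
Now $u$ is a constant multiple of $x\det C-y^t(\adj C)y$, and so
\[
u'''=4\rho u' .
\]
A positive nonconstant solution of this equation grows at least quadratically as $t$ tends to one of $\pm\infty$.
The $\bar g$-speed of $\gamma$ is a constant multiple of $1/u$, so the corresponding ray has finite $\bar g$-length.
It converges in $M$ because $\bar g$ is complete.
Then $u$ is bounded along the ray, which is absurd.

Fourth, we deduce that $L'$ is pointwise a combination of $L$ and $\Id$ on $O$.
We have shown that $P'=aP$ for each joint eigenvector at $q$.
Hence $\Lambda'=a\Lambda$, so $a$ does not depend on the eigenvector.
Since $L'-aL=c'-ac$ on $\cc_q$, neither does $b=c'-ac$.
Thus $L'=aL+b$ on $\cc_q$ and on the range of each joint eigenvector.
These spaces span $D_q$.

Finally, we show that the coefficients are constant.
By Corollary \ref{cor:point}, $L$ is nowhere scalar, so $a$ and $b$ are smooth on $O$.
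The function $G_L=\ip{(L-\tr L)v,v}$ is the coefficient of $s^{m-2}$ in $2I_s$, so it is a first integral, and so is $G_{L'}$.
On $O$, we have $G_{L'}=aG_L+(1-m)b|v|^2$, whence
\[
(va)\,G_L+(1-m)(vb)\,|v|^2=0\qquad\forall v\in D .
\]
The polynomial $|v|^2$ is irreducible over $\R$ and does not divide $G_L$, so $va=vb=0$.
Thus $a$ and $b$ are constant on $O$.
By Lemma \ref{lem:chow}, the first integral $G_{L'-aL-b}$ vanishes on all of $T^*M$.
As $m\geq2$, this means that $L'=aL+b$.
\end{proof}

\begin{lemma}\label{lem:split}
Suppose that $g$ in Theorem \ref{thm:local} is complete.
Then the universal cover of $M$ is a product $M_0\times M_+$, where $TM_0=\Delta_0$ and $TM_+=\Delta_1\oplus\dots\oplus\Delta_r$.
The pair $(g_0,L_0)$ is defined on $M_0$, and $g_0$ is complete.
\end{lemma}

\begin{proof}
Extend $g|_{\Delta_0}$ to a Riemannian metric, by adding an arbitrary metric $g_+$ on $\Delta_1\oplus\dots\oplus\Delta_r$ and making the two summands orthogonal.
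The leaves of $\Delta_0$ are totally geodesic, because $g_0$ is independent of the other variables.

We may arrange that this metric is complete.
Indeed, fix a point, and consider the compact shell between the Carnot--Carath\'eodory spheres of radii $j$ and $j+1$ about it.
A path tangent to $\Delta_0$ that crosses the shell has length at least $1$.
By the Arzel\`a--Ascoli theorem, if $g_+$ is multiplied by a large enough constant, then every path that crosses the shell has length at least $\frac12$.
Multiply $g_+$ by a function that exceeds the $j$th constant on the $j$th shell, for all $j$.

By a theorem of R.~A.~Blumenthal and J.~J.~Hebda \cite{BH}, a complete simply connected Riemannian manifold with a totally geodesic foliation whose orthogonal distribution is integrable is a product, and the two foliations are the product foliations.
The lemma follows.
\end{proof}

\section{Projective maps}

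We now come to the main theorem, and then to its local counterpart for Carnot groups.

\begin{theorem}\label{thm:main}
Let $(M,D,g)$ be a complete connected sub-Riemannian manifold of dimension at least two.
Then at least one of the following holds:
\begin{enumerate}[(i)]
\item the affine maps have index at most two in the group of projective maps;
\item $D=TM$, and $g$ has constant positive sectional curvature.
\end{enumerate}
In case (i), every connected Lie group that acts by projective maps acts by affine maps.
\end{theorem}

\begin{proof}
The last assertion holds because a connected Lie group is generated by squares.
By Theorem \ref{thm:matveev}, we may assume that $D\neq TM$.
We may also assume that some projective map $\phi$ is not affine.

Write $L_\psi$ for the tensor of $\psi^*g$.
It follows from \eqref{eq:L} that
\begin{equation}\label{eq:cocycle}
L_{\chi\psi}=(\psi^*L_\chi)L_\psi
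\end{equation}
for all projective maps $\chi$ and $\psi$.
The metric $\phi^*g$ is complete, so by Theorem \ref{thm:pencil}, every $L_\psi$ lies in the plane $\mathcal S$ spanned by $\Id$ and $L_\phi$.
Therefore the formula $T_\psi Q=(\psi^*Q)L_\psi$ defines an invertible linear map of $\mathcal S$, and $T_{\chi\psi}=T_\psi T_\chi$.
The sign of $\det T_\psi$ is a homomorphism, and it suffices to show that its kernel consists of affine maps.

Suppose that $\det T_\psi>0$ but $\psi$ is not affine, and put $L=L_\psi$.
Then $\Id$ and $L$ form a basis of $\mathcal S$, and $T_\psi\Id=L$.
Write $T_\psi L=aL-b$, so that $b=\det T_\psi>0$ and
\begin{equation}\label{eq:mobius}
\psi^*L=a-bL^{-1}.
\end{equation}
Since $\psi^*L$ is positive, $a>0$.
By \eqref{eq:mobius}, $\psi$ maps eigenspaces of $L$ to eigenspaces of $L$, and transforms the eigenvalues by the increasing function $x\mapsto a-b/x$.
We apply Theorem \ref{thm:local} to $L$.
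At stable points, the $c_i$ are precisely the eigenvalues whose eigenspaces are not integrable.
So this function permutes the $c_i$, and hence fixes each of them.
It follows that $\psi$ preserves every $\Delta_i$.
Its lift to the product in Lemma \ref{lem:split} therefore induces a diffeomorphism $\psi_0$ of $M_0$.

Put $c=c_1$ and $\sigma=|\det(L_0-c)|$.
The ratio of $\det L$ to $\det L_0$ is constant, and $\psi_0^*L_0-c=(b/c)L_0^{-1}(L_0-c)$.
So there are positive constants $\varepsilon$ and $\varepsilon'$ such that
\[
\psi_0^*g_0=\varepsilon\,\frac{g_0(L_0^{-1}\cdot,\cdot)}{\det L_0}
\quad\text{and}\quad
\sigma\circ\psi_0=\varepsilon'\frac{\sigma}{\det L_0}.
\]
Consider the Riemannian metric $\hat g=g_0+\sigma|dy|^2$ on $M_0\times\R^2$.
As a warped product of complete metrics, it is complete.
The manifold is not compact, so the curvature is not a positive constant.
By Lemma \ref{lem:warp}, $\hat L=L_0\oplus c$ is compatible with $\hat g$.
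Define $\Psi(x,y)=(\psi_0(x),ty)$, where $t^2\varepsilon'=\varepsilon/c$.
Then the tensor of $\Psi^*\hat g$ is a constant multiple of $\hat L$, so $\Psi$ is projective.

By Theorem \ref{thm:matveev}, $\Psi^2$ is affine.
By \eqref{eq:cocycle} and \eqref{eq:mobius}, its tensor is a constant multiple of $(\Psi^*\hat L)\hat L=a\hat L-b$.
As $a\neq0$, Corollary \ref{cor:affine} shows that $L_0$ has constant eigenvalues.
Then $\psi$ is affine, which is a contradiction.
\end{proof}

For Carnot groups, the map need only be defined locally.

\begin{theorem}
Let $G$ be a nonabelian Carnot group with a left-invariant metric $g$ on its horizontal bundle, and let $\Omega$ be a connected open subset of $G$.
Every projective diffeomorphism $f$ from $\Omega$ onto an open subset of $G$ is the restriction of the composition of a left translation and a strata-preserving automorphism.
\end{theorem}

\begin{proof}
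After translations, we may assume that $f$ fixes the identity $e$.
Its Pansu derivative $T$ at $e$ is a strata-preserving automorphism, and $T^*g$ is the left-invariant metric that agrees with $f^*g$ at $e$.
Apply Theorem \ref{thm:local} to $g$ and $f^*g$ near $e$.
The Lie algebra of $G$ is the graded algebra associated with the bracket filtration at $e$.
So it is the direct sum of the abelian ideal $T_eM_0$ and the ideals generated by the $(D_i)_e$.
Thus $G=\R^k\times G_1\times\dots\times G_r$.
Both $g$ and $T^*g$ are product metrics; they are Euclidean on $\R^k$ and proportional on each $G_i$, so they have the same geodesics.

Hence $f^*g$ and $T^*g$ are projectively equivalent, and they agree at $e$.
By Corollary \ref{cor:point}, they are equal, and $f\circ T^{-1}$ is a local isometry.
E.~Le~Donne and Ottazzi \cite{LDO} proved that an isometry between connected open subsets of a Carnot group is the restriction of the composition of a left translation and a strata-preserving automorphism.
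The result follows, as $\Omega$ is connected.
\end{proof}

\begin{remarks}
The index two in Theorem \ref{thm:main} occurs on closed manifolds that are not Riemannian, as the following variant of a Riemannian example of Matveev shows.
Let $(N,g_N)$ be a closed contact sub-Riemannian manifold, and put $\lambda(t)=\exp(\frac12\sin t)$.
On $(\R/2\pi\mathbb Z)\times N\times N$, take
\[
g=\lambda\,dt^2+(\lambda-\tfrac12)\,g_N(y)+(2-\lambda)\,g_N(z).
\]
The map $(t,y,z)\mapsto(-t,z,y)$ has tensor $\lambda\oplus\frac12\oplus2$.
It is projective by Theorem \ref{thm:local}, and is not affine by Corollary \ref{cor:affine}.

Completeness cannot be omitted.
On $\R^+\times N$, the cone metric $dr^2+r^2g_N$ is projectively equivalent to
\[
(1+r^2)^{-2}dr^2+r^2(1+r^2)^{-1}g_N,
\]
whose tensor is $(1+r^2)\oplus1$.
The dilations in $r$ are homotheties of the cone.
For the second metric they are projective, and only the identity among them is affine.

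We have assumed throughout that $D$ has constant rank. Structures of varying rank, such as the Grushin plane, are not covered.
\end{remarks}

\end{document}
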